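# Sharp index bounds for the dendrites of a hyperbolic group extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\to H\to G\to Q\to 1$ be an exact sequence of infinite hyperbolic groups. Field proved that the quotient of $\partial H$ by each ending lamination $\Lambda_z$ is a dendrite. We prove that the total branching of this dendrite and the total excess multiplicity of the quotient map, both counted modulo $H$, are at most $-2\chi(H)$. Consequently, for torsion-free $H$, the Cannon–Thurston map $\partial H\to\partial G$ is at most $(2-2\chi(H))$-to-one, whatever $G$ is. These bounds are sharp. They hold although, as we show, the dendrite need not come from an isometric action on an $\mathbb R$-tree.

## 1. Introduction

Let $1\to H\to G\xrightarrow{P}Q\to1$ be an exact sequence of infinite hyperbolic groups. Mitra [M1, M2] constructed the Cannon–Thurston map $\partial i:\partial H\to\partial G$ and an ending lamination $\Lambda_z$ for each $z\in\partial Q$. Write
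$$q_z:\partial H\to D_z=\partial H/\Lambda_z$$
for the quotient map. For $x\in D_z$, let $\operatorname{ord}(x)$ be the number of components of $D_z\setminus\{x\}$, and let $\deg(x)=|q_z^{-1}(x)|$. A *branch point* is a point of order at least 3.

### Previous results

* Field [F], building on Bowditch [Bo], proved that $D_z$ is always a dendrite. Krishna–Sardar [KS] and Halder [Ha] extended the ingredients of her proof to metric bundles.
* For a closed orientable surface group of genus $g$, the theory of geodesic laminations applies, and $\partial i$ is at most $(4g-2)$-to-one [CT, MR].
* If $H=F_N$ and $Q\le\operatorname{Out}(F_N)$ is convex cocompact and purely atoroidal, then $D_z$ is the compactification $\widehat T$ of an $\mathbb R$-tree in the observers' topology. This is due to Kapovich–Lustig [KL] for cyclic $Q$, and to Dowdall–Kapovich–Taylor [DKT] in general. The index theorems of Gaboriau–Levitt [GL] and Coulbois–Hilion [CH] then apply, and $\partial i$ is at most $2N$-to-one.
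* For every hyperbolic $F_N\rtimes\mathbb Z$, Ghosh [Gh] bounded the fibres of $\partial i$ in terms of $N$.
* For arbitrary extensions, Bhattacharyya–Halder–Lazarovich–Mj [BHLM] proved in 2026 that $\partial i$ is uniformly finite-to-one. Their bound counts the vertices of a ball whose radius depends on the hyperbolicity and distortion constants of the extension.

### New results

The group $H$ is virtually a free product of surface groups and a free group, so it has a rational Euler characteristic $\chi(H)<0$. Write $H_x$ for the stabiliser of $x$, and $t^+=\max(t,0)$.

**Theorem 1.** *For every extension as above and every $z\in\partial Q$, the dendrite $D_z$ satisfies*
$$\sum_{[x]\in H\backslash D_z}\frac{(\operatorname{ord}(x)-2)^+}{|H_x|}\le-2\chi(H),\tag{1}$$
$$\sum_{[x]\in H\backslash D_z}\frac{(\deg(x)-2)^+}{|H_x|}\le-2\chi(H).\tag{2}$$
*Here $H_x$ is finite whenever the numerator is nonzero. The branch points form finitely many $H$-orbits and are dense in every arc of $D_z$.*

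**Corollary 2.** *Let $m$ be the largest order of a finite subgroup of $H$. Every fibre of $\partial i$ has at most $2-2m\chi(H)$ points. In particular, $\partial i$ is at most $2N$-to-one for every hyperbolic extension of $F_N$.*

**Theorem 3 (sharpness).** *Let $H$ be the free product of $F_r$ and $s$ closed orientable surface groups of genus at least 2, where $s\ge1$ or $r\ge3$. There is a hyperbolic group $H\rtimes\mathbb Z$ for which one of the two dendrites has a point of degree $2-2\chi(H)$, and the other has a point of order $2-2\chi(H)$. Thus the bounds (1), (2) and that of Corollary 2 are attained for each such $H$.*

The identification with an $\mathbb R$-tree, on which [KL] and [DKT] rely, is false in general.

**Theorem 4.** *There are a hyperbolic group $F_6\rtimes\mathbb Z$ and $z\in\partial\mathbb Z$ such that $D_z$ is not equivariantly homeomorphic to $\widehat T$ for any isometric action of $F_6$ on an $\mathbb R$-tree $T$.*

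We therefore work directly with the dendrite. The proof of (1) adapts the count of [GL] to free products whose surface factors act without a fixed point. Horbez [Ho] treated elliptic factors, and Mutanguha [Mu, Appendix A] observed that for free groups the count needs no metric.

The main new argument is the proof of (2). It is inspired by the Rips machine as used in [CH], the compact heart of [CHL], and Guirardel's core [Gu]. The mechanism in Theorem 4, an upper stratum outgrowing a lower one, also underlies the limit pretrees of [Mu].

## 2. Quoted results

The group $H$ is non-elementary, and $\partial i$ is surjective and $G$-equivariant. Choose compatible Cayley graphs $\Gamma_H,\Gamma_G,\Gamma_Q$ and a geodesic ray $(z_n)_{n\ge0}$ to $z$, as in [F]. Let $X\subset\Gamma_G$ be the preimage of this ray, with its path metric, and let $X_n=P^{-1}(z_n)$. Each $X_n$ is a copy of $\Gamma_H$. The left action of $H$ on $X_n$ is geometric, and so identifies $\partial X_n$ with $\partial H$.

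**(F1)** [M1, Theorem 4.11]. For distinct $a,b\in\partial H$, we have $\partial i(a)=\partial i(b)$ if and only if $(a,b)\in\Lambda_z$ for some $z$.

**(F2)** [F, Theorems A–C and Proposition 5.5]. The graph $X$ is hyperbolic and $\partial X$ is a dendrite. The inclusion $X_0\to X$ extends continuously to a surjection $\partial H\to\partial X$, which identifies distinct points $a,b$ exactly when $(a,b)\in\Lambda_z$. We identify this map with $q_z$. Also, $g\Lambda_z=\Lambda_{P(g)z}$ for $g\in G$.

**(F3)** [KS]. The inclusion $X\to\Gamma_G$ extends continuously to a map $\tau_z:D_z\to\partial G$. Thus $\tau_zq_z=\partial i$.

For distinct $a,b,c\in\partial H$, let $\beta_n(a,b,c)$ be a coarse centre of the ideal triangle $abc$ in $X_n$. Consecutive fibres are related by uniform quasi-isometries that move vertices a distance one in $X$ and induce the identity on $\partial H$. Since $P$ is 1-Lipschitz, $(\beta_n(a,b,c))_n$ is a uniform quasigeodesic in both $X$ and $\Gamma_G$.

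**(F4)** [BHLM, §3.2]. If $q_z(a)=q_z(b)$, then $\beta_n(a,b,c)\to q_z(a)$ in $X\cup\partial X$.

(This also follows from [F, Lemma 5.16]. A geodesic of $X$ joining points far out on the two ends of the line $(a,b)\subset X_0$ passes uniformly close to the ray $(\beta_n)$.)

**(F5)** [BHLM, Theorem A]. The fibres of $\partial i$, and hence those of $q_z$, are finite.

**(F6)** [LMM, Theorem A]. The group $H$ has a finite-index subgroup $S_1*\dots*S_s*F_r$, where the $S_i$ are fundamental groups of closed hyperbolic surfaces.

We also use the following standard facts about a dendrite $D$; see [N, Chapter X].

* Two points $x,x'$ are joined by a unique arc $[x,x']$. Connected subsets are *convex*, meaning that they contain the arc between any two of their points.
* The components of $D\setminus\{x\}$, called the *directions* at $x$, are open. There are only countably many branch points.
* Sets of sufficiently small diameter lie in subcontinua of arbitrarily small diameter.
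* For a subcontinuum $E$, the first-point retraction $\rho_E:D\to E$ is continuous. It is constant on each component $U$ of $D\setminus E$, and $U$ is a direction at $\rho_E(U)$. If $\rho_E(x)\ne\rho_E(x')$, then $[x,x']$ contains both of these points.

Points of order one are *endpoints*, and all other points are *cut points*.

## 3. An index theorem for dendrite quotients

In Sections 3–5, $H=S_1*\dots*S_s*F_r$ is non-elementary and the $S_i$ are closed hyperbolic surface groups. Thus
$$-2\chi(H)=2(r+s)-2-2\sum_i\chi(S_i).\tag{3}$$

**Theorem 5.** *Let $H$ act on a dendrite $D$, and let $q:\partial H\to D$ be a continuous equivariant surjection. Assume the following.*

* **(a)** *The fibres of $q$ are finite.*
* **(b)** *For $h\ne1$, the fixed points $h^\pm\in\partial H$ have distinct images.*
* **(c)** *If $a,b,c,d$ lie in cyclic order on a circle $\partial S_i$, with $q(a)=q(c)$ and $q(b)=q(d)$, then $q(a)=q(b)$.*

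*Put $\deg(x)=|q^{-1}(x)|$. Then both $\sum_{[x]}(\operatorname{ord}(x)-2)^+$ and $\sum_{[x]}(\deg(x)-2)^+$, summed over $H\backslash D$, are at most $-2\chi(H)$.*

Let $c_1,\dots,c_r$ be a basis of $F_r$. Let $B$ be the Bass–Serre tree with vertices $hv_0$, of trivial stabiliser, and *surface vertices* $hv_i$, of stabiliser $hS_ih^{-1}$. Its edges are $[hv_0,hc_jv_0]$ and $[hv_0,hv_i]$. Edge stabilisers are trivial. A *cell* is a vertex or an unoriented edge.

An oriented edge $e$ has origin $o(e)$, terminus $t(e)$ and reverse $\bar e$. The side of $e$ containing $t(e)$ is its *front*. Write $f\ge e$ if some reduced edge path starts with $e$ and ends with $f$. We allow $f=e$.

Replacing each surface vertex by a hyperbolic plane gives a proper cocompact model for $H$. It shows that $\partial H$ is the disjoint union of the ends of $B$ and the circles $\partial H_v$. We set $\partial H_v=\emptyset$ when $H_v=1$. The boundary points in front of $e$ form a clopen set $Z_e$, and
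$$\partial H=Z_e\sqcup Z_{\bar e},\qquad \partial H=\partial H_v\sqcup\bigsqcup_{o(e)=v}Z_e .\tag{4}$$
By properness, for fixed $e$ and $\varepsilon>0$, only finitely many $f\ge e$ have $\operatorname{diam}Z_f>\varepsilon$.

Put $D_v=q(\partial H_v)$ and $a_v(x)=|q^{-1}(x)\cap\partial H_v|$. For a convex set $E\subset D$ and $x\in E$, let $\operatorname{ord}_E(x)$ be the number of directions at $x$ that meet $E$.

**Lemma 6.**

1. *A nontrivial element of $H$ fixes only endpoints of degree one.*
2. *Every direction meets every $H$-orbit. Every nondegenerate arc contains infinitely many branch points.*
3. *For a surface vertex $v$, the set $D_v$ is a nondegenerate subcontinuum, and $H_v$ permutes the components of $D\setminus D_v$ freely. Moreover, $\operatorname{ord}_{D_v}(x)\le a_v(x)$ for $x\in D_v$, and*
$$\sum_{[x]\in H_v\backslash D_v}(a_v(x)-2)^+\le-2\chi(H_v).\tag{5}$$

*Proof.* (1) The fibre over a fixed point of $h\neq1$ is finite and $h$-invariant, so it lies in $\{h^+,h^-\}$. By (b) it is a single point. Hence $h^nx\to q(h^+)$ for every $x\ne q(h^-)$. The direction at $q(h^-)$ containing $q(h^+)$ is open and $h$-invariant, so it contains every such $x$. Thus $q(h^-)$ is an endpoint, and by symmetry so is $q(h^+)$.

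(2) Orbits are dense in $\partial H$, and therefore in $D$. Suppose the interior $I^\circ$ of a nondegenerate arc $I$ contains no branch point. Then $I^\circ=\rho_I^{-1}(I^\circ)$ is open in $D$. The points $q(h^+)$ are dense, so $I^\circ$ contains one of them. This is impossible, since they are endpoints.

(3) The set $D_v$ is nondegenerate by (a). An element of $H_v$ preserving a component $U$ of $D\setminus D_v$ fixes the cut point $\rho_{D_v}(U)$, so it is trivial. A circle minus $k\geq1$ points has $k$ components, which gives $\operatorname{ord}_{D_v}(x)\le a_v(x)$.

If $a_v(x)\ge3$, then $q^{-1}(x)\cap\partial H_v$ spans an ideal polygon in $\mathbb H^2$ of area $\pi(a_v(x)-2)$. These polygons are disjoint by (c), and $H_v$ permutes them freely by (1). The quotient surface has area $-2\pi\chi(H_v)$, which gives (5). ∎

## 4. Counting branch points

We prove the first inequality of Theorem 5.

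For a convex set $E$, put $j_E(x)=\operatorname{ord}_E(x)-2$ if $x\in E$, and $j_E(x)=0$ otherwise. A *finite tree* is the convex hull of a nonempty finite set. For every finite tree $E$, including a single point, $\sum_xj_E(x)=-2$.

Fix branch points $x_1,\dots,x_n$ in distinct orbits, and integers $3\le k_l\le\operatorname{ord}(x_l)$. It suffices to prove that $\sum_l(k_l-2)\le-2\chi(H)$.

Choose a cut point $p$, and a finite symmetric generating set consisting of the $c_j^{\pm1}$ and elements of the $S_i$. Let $T_i$ be the set of cut points of the dendrite $D_{v_i}$. It is convex and dense in $D_{v_i}$. Let $L$ be the convex hull of $\{gp:|g|\le R\}$. By Lemma 6(2), for large $R\ge1$,
$$x_l\in L,\qquad \operatorname{ord}_L(x_l)\ge k_l,\qquad \operatorname{ord}_L(p)\ge2,\qquad L\cap T_i\ne\emptyset .$$
Assign convex sets to the cells of $B$ by
$$L_{hv_0}=hL,\qquad L_{hv_i}=h(T_i\cup S_iL),\qquad L_{[v,w]}=L_v\cap L_w .$$
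All these sets consist of cut points of $D$, on which $H$ acts freely. Each edge is assigned a finite tree. Write $j_\sigma$ for $j_{L_\sigma}$.

**Claim.** *The function $j_{v_i}$ is supported on finitely many $S_i$-orbits, and its sum over $S_i$-orbits is at most $-2\chi(S_i)$.*

The set $E=L_{v_i}\cap D_{v_i}$ consists of $T_i$ and some endpoints of $D_{v_i}$. The latter are translates of endpoints of the finite tree $L\cap D_{v_i}$, so they form finitely many orbits. Thus the claim holds for $j_E$, by Lemma 6(3).

The tree $L$ meets only finitely many components $U$ of $D\setminus D_{v_i}$, and $S_i$ permutes these components freely. So $L_{v_i}$ is obtained from $E$ by attaching finitely many free orbits of finite trees $L_{v_i}\cap\overline U$, each at one of its endpoints. Each attachment adds $1$ at the attaching point and a total of $-1$ in $U$. This proves the claim.

Now put
$$J(x)=\sum_{v}j_v(x)-\sum_ej_e(x),$$
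summing over the vertices and unoriented edges of $B$. The pairs $(\sigma,x)$ with $j_\sigma(x)\ne0$ form finitely many $H$-orbits, and each such $x$ has trivial stabiliser. So these sums are finite. Grouping the orbits of pairs by $\sigma$ and using (3), we get
$$\sum_{[x]}J(x)\le-2-2\sum_i\chi(S_i)+2(r+s)=-2\chi(H).\tag{6}$$

Fix $x$. The cells $\sigma$ with $x\in L_\sigma$ form a subforest of $B$. Let $\ell$ be a component of it, and let $u$ be a vertex of $\ell$. Choose a finite subtree $\mathcal G\subset\ell$ containing $u$ and all cells of $\ell$ with $j_\sigma(x)\ne0$.

For a direction $\eta$ at $x$, let $\mathcal G_\eta\subset\mathcal G$ be the subforest of cells $\sigma$ with $L_\sigma\cap\eta\ne\emptyset$. A nonempty finite forest has Euler characteristic at least 1. So the contribution of $\ell$ to $J(x)$ is
$$\sum_\eta\chi(\mathcal G_\eta)-2\chi(\mathcal G)\ \ge\ \operatorname{ord}_{L_u}(x)-2.\tag{7}$$

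We can always choose $u$ with $\operatorname{ord}_{L_u}(x)\ge2$. If $\ell$ is a single surface vertex $hv_i$, then $x\in hT_i$, and this is clear. Otherwise $\ell$ contains a vertex $hv_0$, which works unless $x$ is an endpoint of $hL$. In that case $x=hg_1\cdots g_kp$ for some generators $g_1,\dots,g_k$ with $k\le R$. Then $x\in hg_1\cdots g_jL$ for every $j$. Consecutive vertices $hg_1\cdots g_jv_0$ are adjacent or share a surface neighbour, so they all lie in $\ell$. At the last one the order is $\operatorname{ord}_L(p)\ge2$.

Thus every component contributes a nonnegative amount. Taking $u=v_0$ in (7) gives $J(x_l)\ge k_l-2$. Now (6) proves the first inequality. ∎

## 5. Counting fibres

We prove the second inequality of Theorem 5. If $H=S_1$, it is (5). So assume $H\ne S_1$. Then every $Z_e$ is nonempty.

The plan is to unfold $B$ until the branching of finitely many given fibres is visible in the valences of a finite graph of rank $r$. The following lemma supplies the points at which to unfold.

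**Lemma 7.** *The interior of every nondegenerate arc contains a point $y$ with $\operatorname{ord}(y)=2$ and $\deg(y)\le2$.*

*Proof.* Let $\Phi_n\subset D$ be the closed set of points having three preimages at mutual distances at least $1/n$. If the lemma fails for some arc, that arc is covered by the $\Phi_n$ and a countable set. By Baire's theorem, some $\Phi_n$ contains a nondegenerate subarc.

By Lemma 6(2) and Section 4, this subarc contains infinitely many points of a single orbit $Hx$. Since $q^{-1}(x)$ is finite, infinitely many elements of $H$ send one fixed triple in $q^{-1}(x)$ to a $1/n$-separated triple. This contradicts the proper discontinuity of the action on distinct triples of $\partial H$. ∎

### Step 1. Singular pairs

Let $E(v,x)$ be the set of oriented edges $e$ with $o(e)=v$ and $x\in q(Z_e)$. Put $d_v(x)=|E(v,x)|$. If $\deg(x)\ge2$, then
$$\deg(x)-2=\sum_v\big(d_v(x)+a_v(x)-2\big)^+.\tag{8}$$
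To see this, attach to each vertex $v$ one ray for each point of $q^{-1}(x)\cap\partial H_v$. Then $q^{-1}(x)$ becomes a finite set of ends of a tree, and (8) is the usual valence formula for its convex hull.

Fix finitely many orbits of points of degree at least 3. Call $(v,x)$ *singular* if $x$ lies in one of these orbits and $d_v(x)+a_v(x)\ge3$. There are finitely many orbits of singular pairs, and each pair has trivial stabiliser. For a singular pair put
$$k(v,x)=\begin{cases}d_v(x)&\text{if }x\in D_v,\\ d_v(x)-2&\text{if }x\notin D_v.\end{cases}$$
Then $d_v(x)+a_v(x)-2\le k(v,x)+(a_v(x)-2)^+$. By (3), (5) and (8), it suffices to prove
$$\sum_{[(v,x)]\text{ singular}}k(v,x)\le2(r+s)-2.\tag{9}$$

### Step 2. The core

Let $M_e$ be the smallest subcontinuum containing $q(Z_e)$. Define
$$\Omega_e=q(Z_e)\cap q(Z_{\bar e}),\qquad K_e=M_e\cap M_{\bar e},\qquad K_v=\bigcap_{t(e)=v}M_e .$$
Since $D$ is connected, $\Omega_e\ne\emptyset$. The sets $K_\sigma$ are closed and convex, with $\Omega_e\subset K_e$ and $D_v\subset K_v$. If $e\ne f$ and $t(e)=t(f)$, then $Z_{\bar f}\subset Z_e$. Therefore
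$$K_f=K_{t(f)}\cap M_{\bar f}.\tag{10}$$
In particular, $K_f\subset K_v$ for both endpoints $v$ of $f$.

A *slit* is a pair $(e,y)$ in which $e$ is an oriented edge, $y\in K_e\setminus q(Z_e)$, and $\operatorname{ord}(y)=2$. For a slit $(e,y)$, the set $q(Z_{\bar e})$ is a neighbourhood of $y$. In particular, $(\bar e,y)$ is not a slit.

Given a slit $(e,y)$, only finitely many $f\ge e$ satisfy $y\in K_f$. Indeed, each $M_f$ meets the compact set $q(Z_e)$, and all but finitely many have diameter less than $\operatorname{dist}(y,q(Z_e))$.

It follows that any finite set of slits lies in an $H$-invariant set $\mathcal W$ of slits that has finitely many orbits and satisfies
$$(e,y)\in\mathcal W,\quad f\ge e,\quad y\in K_f\quad\Longrightarrow\quad(f,y)\in\mathcal W.\tag{11}$$

### Step 3. Unfolding along slits

Fix any such $\mathcal W$. Put
$$Y_e=\{y:(e,y)\in\mathcal W\text{ or }(\bar e,y)\in\mathcal W\},$$
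$$Y_v=\{y:(f,y)\in\mathcal W\text{ for some }f\text{ with }t(f)=v\},$$
and $K'_\sigma=K_\sigma\setminus Y_\sigma$. These sets have four properties.

**(i)** *We have $\Omega_e\subset K'_e$ and $D_v\subset K'_v$.* This follows from the definition of a slit.

**(ii)** *If $v$ is an endpoint of $e$, then $K'_e\subset K'_v$.* Suppose $y\in K_e$ and $(f,y)\in\mathcal W$ with $t(f)=v$. One orientation of $e$ is $\ge f$, so $y\in Y_e$ by (11).

**(iii)** *If $(e,y)\in\mathcal W$ and $v$ is in front of $e$, then $y\notin K'_v$.* Take $f\ge e$ with $t(f)=v$. Then $y\in q(Z_{\bar f})$. If $y\in K_v$, then $y\in K_f$ by (10), and so $y\in Y_v$ by (11).

**(iv)** *Each $Y_e$ is finite, and each $Y_v$ meets every arc in a finite set.* Each $Y_\sigma$ is a finite union of $H_\sigma$-orbits, so only surface vertices $v$ need an argument. An arc meets at most two components of $D\setminus D_v$. By Lemma 6(3), each component contains at most one point of each $H_v$-orbit. Finally, $Y_v$ misses $D_v$.

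Define a graph $B'$ whose cells are the pairs $(\sigma,C)$, where $\sigma$ is a cell of $B$ and $C$ is a component of $K'_\sigma$. Incidence is given by (ii). The group $H$ acts on $B'$, and the projection $B'\to B$ is equivariant. There are finitely many orbits of edges, because each $Y_e$ is a finite set of points of order two.

**Lemma 8.** *The graph $B'$ is a tree.*

*Proof. Connectedness.* Every edge of $B$ lifts to $B'$, by (i). So it suffices to connect any two vertices lying over the same vertex $v$. By (iv), it suffices to treat an arc $I\subset K_v$ that meets $Y_v$ in a single interior point $y$, and to connect the two vertices determined by the halves of $I\setminus\{y\}$.

Choose $(f_1,y)\in\mathcal W$ with $t(f_1)=v$. If $y\in Y_{o(f_1)}$, choose $(f_2,y)\in\mathcal W$ with $t(f_2)=o(f_1)$, and continue in this way. This walk never backtracks, because $(f,y)$ and $(\bar f,y)$ are not both slits. Since $H_y=1$, only finitely many slits in $\mathcal W$ involve $y$. So the walk stops at a vertex $u$ with $y\notin Y_u$.

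Each $M_{\bar f_j}$ is a neighbourhood of $y$. By (10) and (iv), we can shrink $I$ around $y$ so that $I\subset K_\sigma$ and $I\setminus\{y\}\subset K'_\sigma$ for every cell $\sigma$ of the walk. The two halves of $I\setminus\{y\}$ then define two lifts of the walk to $B'$. These lifts end at the same vertex, since $I\subset K'_u$.

*Every edge separates.* Fix an edge $(e,C)$ of $B'$, and let $\rho=\rho_{\overline C}$. For $y\in Y_e$, exactly one orientation $e_y$ of $e$ satisfies $(e_y,y)\in\mathcal W$. Call the side of $e$ containing $o(e_y)$ the *home side* of $y$. For a vertex $v$ of $B$ and $x\in K'_v$, define
$$\epsilon(v,x)=\begin{cases}\text{the home side of }\rho(x)&\text{if }\rho(x)\in Y_e,\\ \text{the side of }e\text{ containing }v&\text{otherwise.}\end{cases}$$

Suppose $\epsilon(v,x)$ is not the side containing $v$. Then $y=\rho(x)$ lies in $Y_e$ and $v$ is in front of $e_y$, so $y\notin K'_v$ by (iii). Any arc from $x$ to a point with a different image under $\rho$ passes through $y$. Hence $\rho$ is constant on the component of $K'_v$ containing $x$. This shows that $\epsilon$ is a well-defined function on the vertices of $B'$.

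The function $\epsilon$ takes equal values at the two ends of any edge that does not lie over $e$. Consider next an edge $(e,C')$ with $C'\ne C$, and let $x\in C'$. An arc from $C$ to $x$ lies in $K_e$, and its first point in $Y_e$ is $\rho(x)$. So the two values are again equal. At the ends of $(e,C)$ the values differ. Thus $(e,C)$ lies on no cycle. ∎

Edge stabilisers in $B'$ are trivial, and there are no inversions. Over each surface vertex $v$ there is one *marked* vertex $(v,C)$, the one with $D_v\subset C$. Its stabiliser is $H_v$. All other vertices have trivial stabiliser, since an element fixing two vertices of $B'$ fixes an edge.

Hence $\Gamma=H\backslash B'$ is a finite connected graph with $s$ marked vertices. By Bass–Serre theory,
$$\pi_1\Gamma\cong H/\langle\!\langle S_1,\dots,S_s\rangle\!\rangle\cong F_r .$$

Call an edge $(e,C)$ *essential* if $C\cap\Omega_e\ne\emptyset$. Let $\Gamma_0\subset\Gamma$ consist of the images of the essential edges, their endpoints, and the marked vertices.

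Every unmarked vertex of $\Gamma_0$ has valence at least two in $\Gamma_0$. Indeed, let $(v,C)$ be unmarked, and let $x\in C\cap\Omega_e$ with $o(e)=v$. Since $x\notin D_v$, (4) gives a second edge $e'$ with $o(e')=v$ and $x\in\Omega_{e'}$.

As $\Gamma_0$ is nonempty, $\chi(\Gamma_0)\ge1-r$. With valences taken in $\Gamma_0$, we obtain
$$\sum_{\text{unmarked}}(\operatorname{val}-2)+\sum_{\text{marked}}\operatorname{val}=-2\chi(\Gamma_0)+2s\le2(r+s)-2,\tag{12}$$
and every term on the left is nonnegative.

### Step 4. Choosing the slits

If $(v,x)$ is singular and $e\in E(v,x)$, then $x\in\Omega_e$. For a fixed oriented edge $e$ with origin $v$, there are only finitely many such $x$. This is because the pairs $(e,x)$ form finitely many orbits and $H_e=1$.

For any two distinct such points $x,x'$, use Lemma 7 to choose a point $y=y(e,x,x')$ in the interior of $[x,x']$, with $\operatorname{ord}(y)=2$ and $\deg(y)\le2$. Make these choices equivariantly.

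If $f\in E(v,x)\cup E(v,x')$ and $y\in K_f\setminus\Omega_f$, then one of $(f,y)$ and $(\bar f,y)$ is a slit. These slits form finitely many orbits, so we can take $\mathcal W$ to contain them all. For $y=y(e,x,x')$ we then have
$$f\in E(v,x)\cup E(v,x')\ \text{ and }\ y\in K'_f\quad\Longrightarrow\quad y\in q(Z_f).\tag{13}$$

### Step 5. The count

By (i), each singular pair $(v,x)$ determines a vertex $(v,C)$ of $B'$ with $x\in C$. This vertex projects into $\Gamma_0$. Fix one such vertex, and consider all $x\in C$ for which $(v,x)$ is singular.

Choose a *root* $O\subset C$ as follows. If the vertex is marked, let $O=D_v$. Otherwise let $O$ consist of one of the points $x$ under consideration. Put $I_x=[x,\rho_O(x)]$.

For $e\in E(v,x)$, let $C_e(x)$ be the component of $K'_e$ containing $x$. The sets $C_e(x)\cap I_x$ are initial subintervals of $I_x$, so they are linearly ordered by inclusion. If $x\notin D_v$, discard two edges of $E(v,x)$ for which these intervals are largest. If $x\in D_v$, discard none. Make the choices equivariantly under the stabiliser of $(v,C)$. Exactly $k(v,x)$ edges are retained at $x$.

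Send each retained pair $(x,e)$ to the oriented essential edge $(e,C_e(x))$, which starts at $(v,C)$. We claim that this map is injective.

Suppose instead that $(x,e)$ and $(x',e)$ are retained, with $x\neq x'$ and $C_e(x)=C_e(x')$. Then $y=y(e,x,x')$ lies in $C_e(x)$, and
$$y\in[x,x']\subset I_x\cup[\rho_O(x),\rho_O(x')]\cup I_{x'} .$$

* Suppose $y\in I_x$. Since $y\ne x$, the arc $I_x$ is nondegenerate, so two edges were discarded at $x$. Their intervals contain that of $e$, and hence contain $y$. By (13), $y\in q(Z_f)$ for three distinct edges $f$ with origin $v$. The case $y\in I_{x'}$ is symmetric.
* Otherwise $y$ is interior to $[\rho_O(x),\rho_O(x')]$, and $O=D_v$. Lemma 6(3) gives $a_v(y)\ge2$, and (13) gives $y\in q(Z_e)$.

In both cases (4) gives $\deg(y)\ge3$, a contradiction. This proves the claim.

The injection is equivariant under the stabiliser of $(v,C)$, so it is injective on orbits. Therefore the sum of $k(v,x)$ over the orbits of singular pairs belonging to a given vertex of $\Gamma_0$ is at most the valence of that vertex.

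At an unmarked vertex, with root $O=\{x_0\}$, the injection also misses the two essential edges $(e,C_e(x_0))$ discarded at $x_0$. Indeed, suppose a retained pair $(x,e)$ with $x\ne x_0$ had $C_e(x)=C_e(x_0)$. Then $y(e,x,x_0)\in C_e(x)\cap I_x$, and the first case above gives a contradiction. So at an unmarked vertex the sum is at most the valence minus two.

Summing over the vertices and using (12) proves (9). This completes the proof of Theorem 5. ∎

## 6. Proofs of Theorem 1 and Corollary 2

We return to an arbitrary extension.

**Proof of Theorem 1.** Let $H_0=S_1*\dots*S_s*F_r$ be the finite-index subgroup given by (F6). We check the hypotheses of Theorem 5 for $H_0$ and $q_z$.

Hypothesis (a) is (F5). A nontrivial $h\in H_0$ has infinite order, so $\partial i(h^+)$ and $\partial i(h^-)$ are its two distinct fixed points in $\partial G$. Since $\partial i$ factors through $q_z$, this gives (b).

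For (c), first let $a,b,c,d$ lie in cyclic order on $\partial\mathbb H^2$. The centre of $abc$ is uniformly close to the centre of $abd$ or to that of $cbd$. To see this, normalise so that $a=0$, $b=\infty$ and $c=1$. Then $d\in(0,1)$. The first alternative holds if $d\ge1/2$, and the second if $d\le1/2$.

The circles $h\partial S_j$, for $h\in H_0$, bound uniformly quasi-isometrically embedded hyperbolic planes in $\Gamma_H$. So the same statement holds uniformly in $\Gamma_H$ for quadruples on these circles. These circles are exactly the nondegenerate components of $\partial H$, so $G$ permutes them, preserving cyclic order up to reversal. For $g\in X_n$, left multiplication by $g^{-1}$ is an isometry $X_n\to\Gamma_H$ that induces the action of $g^{-1}$ on $\partial H$. Hence the statement holds in $X_n$, with a constant independent of $n$.

Now let $a,b,c,d$ be as in (c). By (F4), $\beta_n(a,b,c)$ converges to $q_z(a)$, while $\beta_n(a,b,d)$ and $\beta_n(c,b,d)$ both converge to $q_z(b)$. Thus $q_z(a)=q_z(b)$, proving (c).

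Theorem 5 now gives both inequalities for $H_0$. If $x$ has order or degree at least 3, then $H_x\cap H_0=1$ by Lemma 6(1). So $H_x$ is finite, and $Hx$ splits into exactly $[H:H_0]/|H_x|$ orbits of $H_0$. Dividing by $[H:H_0]$ gives (1) and (2). The last assertion follows from Theorem 5 and Lemma 6(2). ∎

The next lemma is known in several forms; compare [BHLM, §3.2].

**Lemma 9.** *Suppose $A=(\partial i)^{-1}(\xi)$ has at least two points. Then $A$ is a fibre of $q_z$ for a unique $z$, and $q_w$ is injective on $A$ for all $w\ne z$. Every quasigeodesic ray of $\Gamma_G$ converging to $\xi$ projects to a path converging to $z$.*

*Proof.* Let $a,b\in A$ be distinct. By (F1), $(a,b)\in\Lambda_z$ for some $z$. For any third point $c\in\partial H$, (F3) and (F4) show that the quasigeodesic $(\beta_n(a,b,c))$ converges to $\xi$ in $\Gamma_G$. It projects to a geodesic ray converging to $z$.

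Any two quasigeodesic rays converging to $\xi$ are at finite Hausdorff distance. This proves the last assertion and shows that $z$ depends only on $\xi$. The rest follows from (F1) and (F2). ∎

**Proof of Corollary 2.** By Lemma 9, a fibre of $\partial i$ with at least three points equals $q_z^{-1}(x)$ for some $z$ and $x$. By (2), $\deg(x)-2\le-2|H_x|\chi(H)\le-2m\chi(H)$. ∎

## 7. Proof of Theorem 3

**A point of maximal degree.** By Lemma 9 and Corollary 2, it suffices to find a fibre of $\partial i$ with at least $2-2\chi(H)$ points. For $s=0$ and every $r\ge3$, a hyperbolic group $F_r\rtimes\mathbb Z$ with a fibre of size $2r$ is given in [KL]; see the paragraph following their Theorem A.

Suppose $s\ge1$, and let $S_i$ have genus $g_i$. By [MS], the corresponding surface has a pseudo-Anosov map with a single singularity, which has $4g_i-2$ prongs. After passing to powers, we may assume that the first map fixes $r$ nonsingular points, and that all prongs at these points and at the singularities are fixed. Let $G_i=S_i\rtimes\mathbb Z$ be the hyperbolic mapping torus groups.

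A fixed point with $k$ fixed prongs determines an element of $G_i$ that maps to $1\in\mathbb Z$ and has $k$ attracting fixed points on $\partial S_i$. Distinct fixed points determine non-conjugate elements, since they lie in distinct Nielsen classes. Let $t_i\in G_i$ correspond to the singularity. Let $u_j=w_jt_1\in G_1$, with $w_j\in S_1$, correspond to the $r$ nonsingular points.

Define $G=H\rtimes\langle t\rangle$ by letting $t$ act on $S_i$ as $t_i$ does, and setting $tc_jt^{-1}=c_jw_j$. The last relation says that $t=c_ju_jc_j^{-1}$. So $G$ is the fundamental group of a graph of groups with vertex groups $\langle t\rangle,G_1,\dots,G_s$, whose edges identify $t$ with the $t_i$ and the $u_j$.

The edge groups in each $G_i$ are maximal cyclic and pairwise non-conjugate, so they form a malnormal family of quasiconvex subgroups. The splitting is therefore acylindrical, and $G$ is hyperbolic by the combination theorem [BF].

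The element $t$ preserves the disjoint circles $\partial S_i$ and $c_j\partial S_1$ in $\partial H$. Its restrictions to them have $4g_i-2$ and $2$ attracting fixed points, respectively. Let $a$ be one of these points. By (F5), $a=\lim t^nb$ for some $b$ with $\partial i(b)\ne t^{-\infty}$. Hence $\partial i(a)=t^{+\infty}$. The fibre over $t^{+\infty}$ thus has at least
$$\sum_i(4g_i-2)+2r=2-2\chi(H)$$
points.

**A point of maximal order.** In either case, let $A=(\partial i)^{-1}(\xi)$ be the fibre just found. Write $\partial\mathbb Z=\{z,w\}$, where $A$ is a fibre of $q_z$. By (F2), $G$ acts on both dendrites, and $\tau_z,\tau_w$ are $G$-equivariant.

By (2), $G$ permutes finitely many $H$-orbits of points of degree at least 3 in $D_z$. So some $g\in G\setminus H$ preserves $A$. Replacing $g$ by a nonzero power, we may assume that $g$ fixes $A$ pointwise and that $\xi=g^{-\infty}$.

Lemma 9 gives $z=\lim P(g^{-n})$, and hence $w=\lim P(g^n)$. It also shows that $\tau_w^{-1}(g^{+\infty})$ is a single point $p$, and that $\tau_w^{-1}(\xi)=q_w(A)$ has $|A|$ points.

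The arc between any two points of $q_w(A)$ is $g$-invariant. Choose $x$ on this arc outside $q_w(A)$. Then $\tau_w(g^nx)\to g^{+\infty}$, so by compactness the arc contains $p$. Since $p\notin q_w(A)$, the points of $q_w(A)$ lie in distinct directions at $p$. Thus $\operatorname{ord}(p)\ge2-2\chi(H)$, and (1) gives equality. ∎

## 8. Proof of Theorem 4

Let $V=F(a_1,a_2,a_3)$. Let $\alpha$ be the cube of the automorphism
$$a_1\mapsto a_2,\qquad a_2\mapsto a_3,\qquad a_3\mapsto a_1a_2 .$$
This is a standard example of an *atoroidal* automorphism, meaning that it has no nontrivial periodic conjugacy class; see [GS] and [BH, Theorem 4.1]. Each $\alpha(a_i)$ is a positive word of length at least two.

Let $\alpha'$ be the copy of $\alpha$ on $W=F(b_1,b_2,b_3)$. Define an automorphism $\phi$ of $H=V*W$ by
$$\phi(a_i)=\alpha(a_i),\qquad\phi(b_i)=\alpha'(b_i)\,\alpha(a_i).$$

**The automorphism $\phi$ is atoroidal.** Suppose that $\psi=\operatorname{ad}_u\circ\phi^k$ fixes some $g\ne1$, where $k\ge1$. Since $\phi$ induces $\alpha'$ on the quotient $W$, the element $g$ lies in
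$$N=\ker(H\to W)=\mathop{*}_{w\in W}wVw^{-1}.$$
Up to conjugacy in $N$, the map $\psi$ permutes these free factors by $\theta(w)=\bar u\,\alpha'^k(w)$, where $\bar u$ is the image of $u$ in $W$. If $w$ and $w'$ are $\theta$-periodic, then $w^{-1}w'$ is $\alpha'$-periodic. So $\theta$ has at most one periodic point.

For $E\subset W$, let $N_E$ be the quotient of $N$ obtained by killing the factors indexed outside $E$. Consider the minimal sets $E$ for which $g$ survives in $N_E$. They are nonempty, they lie in the finite set of indices occurring in $g$, and they are permuted by $\theta$. Their union is therefore a single fixed point $w$ of $\theta$.

Thus $g$ survives in $N_{\{w\}}\cong V$. On this quotient $\psi$ acts as $\alpha^k$ composed with an inner automorphism. This contradicts the atoroidality of $\alpha$.

By Brinkmann's theorem [Br], atoroidal automorphisms have hyperbolic mapping tori. So $G=\langle H,t\mid t^{-1}ht=\phi(h)\rangle$ is hyperbolic. Generate $G$ by the $a_i$, the $b_i$ and $t$, and take $z=\lim P(t^n)$. Then $X_n$ is the tree $t^n\Gamma_H$.

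**Positive paths embed in $D_z$.** Define $f:X_n\to X_{n+1}$ on vertices by $f(g)=gt$. Extend it by mapping each edge labelled $x$ linearly onto the path labelled $\phi(x)$. The map $f$ is continuous and $H$-equivariant, and its forward orbits are uniform quasigeodesics in $X$. Hence
$$F(p)=\lim_{k\to\infty}f^k(p)\in\partial X=D_z$$
is continuous and equivariant on each $X_n$, and $F\circ f=F$.

If $p\ne p'$ lie on a positively labelled path in $X_n$, then
$$d_{X_{n+k}}(f^kp,f^kp')\ge2^kd_{X_n}(p,p').$$
The fibres are uniformly properly embedded in $X$, so $d_X(f^kp,f^kp')\to\infty$. Two asymptotic orbits would stay a bounded distance apart at equal heights. Hence $F(p)\ne F(p')$.

So $F$ embeds every finite positive path. Every vertex is interior to such a path, so vertices map to cut points.

**There is no invariant length.** The cut points of $\widehat T$ lie in $T$. An equivariant homeomorphism $D_z\cong\widehat T$ would therefore give an $H$-invariant metric on the cut points of $D_z$ that is additive along arcs.

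Suppose such a metric exists. Let $\ell_n(x)>0$ be the distance between the $F$-images of the endpoints of an edge of $X_n$ labelled $x$. This does not depend on the edge, because $H$ acts transitively on such edges. By additivity, $\ell_0(x)$ is the sum of $\ell_n(y)$ over the letters $y$ of $\phi^n(x)$.

Let $M_{ij}$ be the number of occurrences of $a_j$ in $\alpha(a_i)$. The corresponding matrix for $\phi^n$ is
$$\begin{pmatrix}M&0\\M&M\end{pmatrix}^n=\begin{pmatrix}M^n&0\\nM^n&M^n\end{pmatrix}.$$
Therefore $\ell_0(b_1)\ge n\,\ell_0(a_1)$ for every $n$. This is impossible, since $\ell_0(a_1)>0$. ∎
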